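\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\L{\mathcal{L}}

\begin{document}
\title[Optimal and algebraic cobordisms between torus knots]{On optimal and algebraic cobordisms between torus knots, and symplectic embeddings of ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide for almost all pairs of torus knots whether they are joined by a smooth cobordism whose genus is the difference of their slice genera. If $(a+1)(b+1)\leq(p+1)(q+1)$, then such a cobordism from $T_{a,b}$ to $T_{p,q}$ exists if and only if the open ellipsoid with parameters $a,b$ embeds symplectically into the ellipsoid with parameters $p,q$. In that case it can be chosen to be a piece of an algebraic curve. In particular, the semigroup obstruction from knot Floer homology is complete in this range, and the Fibonacci staircase of McDuff and Schlenk governs cobordisms to the knots $T_{n,n+1}$. The semigroup criterion extends to cobordisms from arbitrary algebraic knots to torus knots.
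\end{abstract}
\maketitle

\section{Introduction}
The slice genus of torus knots has been known since Kronheimer and Mrowka proved the local Thom conjecture~\cite{KM}. The relative version of the problem asks for the smallest genus of a smooth cobordism between two torus knots, and it is open. Even the first case, in which the answer is the difference of the two slice genera, has been decided only for special families. This case is the smooth counterpart of the adjacency problem for plane curve singularities, and it motivated the work of Feller and Krcatovich on $\Upsilon$ and the braid index~\cite{FK}.

In this article we settle that case for almost all pairs of torus knots. We fix some terminology first.

The \emph{cobordism distance} $d(K,L)$ is the smallest genus of a connected smooth oriented cobordism in $S^3\times[0,1]$ between the knots $K$ and $L$. It is at least $g_4(L)-g_4(K)$, where $g_4$ is the slice genus. A cobordism of genus $g_4(L)-g_4(K)$ is an \emph{optimal cobordism from $K$ to $L$}. Suppose that a smooth algebraic curve in $\C^2$ meets two concentric spheres transversally, the smaller in $K$ and the larger in $L$. The part of the curve between the spheres is an \emph{algebraic cobordism from $K$ to $L$}. Algebraic cobordisms are optimal by~\cite{KM}.

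An \emph{algebraic knot} $K$ is the link of an irreducible plane curve singularity $Z$. The intersection multiplicities of $Z$ with other germs form a semigroup $S_K$, and we write
\[H_K(n)=\#\{s\in S_K\mid s<n\}.\]
Torus knots $T_{a,b}$ are always taken with $2\leq a<b$ coprime. Their semigroup is generated by $a$ and $b$. Finally, we consider the ellipsoids
\[E(a,b)=\left\{(z_1,z_2)\in\C^2\ \middle|\ \frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}\leq1\right\}.\]

\begin{theorem}\label{thm:torus}
Let $T_{a,b}$ and $T_{p,q}$ be torus knots with
\begin{equation}\label{eq:range}
(a+1)(b+1)\leq(p+1)(q+1).
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item[(i)] There is an optimal cobordism from $T_{a,b}$ to $T_{p,q}$.
\item[(ii)] There is an algebraic cobordism from $T_{a,b}$ to $T_{p,q}$.
\item[(iii)] $H_{T_{a,b}}(n)\geq H_{T_{p,q}}(n)$ for all $n$.
\item[(iv)] The interior of $E(a,b)$ embeds symplectically into $E(p,q)$.
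\end{enumerate}
\end{theorem}

Condition (iii) is a finite check, since $H_K(n)=n-g_4(K)$ for $n\geq 2g_4(K)$. Inequality~\eqref{eq:range} can be rewritten as $g_4(T_{p,q})-g_4(T_{a,b})\geq(a+b)-(p+q)$. No optimal cobordism exists when the left-hand side is negative, so the only pairs left undecided are those with
\begin{equation}\label{eq:strip}
0\leq g_4(T_{p,q})-g_4(T_{a,b})<(a+b)-(p+q).
\end{equation}
The number of pairs of torus knots with parameters at most $N$ has order $N^4$. Only $O(N^3\log N)$ of them satisfy~\eqref{eq:strip}, because $a,b,p$ then confine $q$ to an interval of length $O(N/p)$. Some hypothesis like~\eqref{eq:range} is needed; see Example~\ref{ex:needed}.

We state two consequences. Let $c(s)$ be the infimum of all $\mu$ such that $E(1,s)$ embeds symplectically into the ball $E(\mu,\mu)$. McDuff and Schlenk computed this function~\cite{MSc}. Between $1$ and the fourth power of the golden ratio, its graph is an infinite staircase whose steps are given by ratios of Fibonacci numbers. For $s\geq(17/6)^2$ it equals $\sqrt s$. The same staircase appears in knot theory.

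\begin{corollary}\label{cor:staircase}
Let $n(a,b)$ be the smallest $n$ such that there is an optimal cobordism from $T_{a,b}$ to $T_{n,n+1}$. Then
\[\bigl|\,n(a,b)-a\,c(b/a)\,\bigr|\leq\sqrt{b/a}+2.\]
\end{corollary}

Feller and Krcatovich~\cite{FK} and Wang~\cite{Wang} showed that there is no optimal cobordism from an algebraic knot to an algebraic knot of smaller braid index. At the other extreme, all obstructions disappear in the range~\eqref{eq:range} once the braid index grows by a fixed factor.

\begin{corollary}\label{cor:stable}
If $6a\leq p$ and~\eqref{eq:range} holds, then there is an algebraic cobordism from $T_{a,b}$ to $T_{p,q}$.
\end{corollary}

Theorem~\ref{thm:torus} is deduced from a statement in which the smaller knot is any algebraic knot. The \emph{multiplicity sequence} $w_1,\dots,w_r$ of $K$ lists the multiplicities of the strict transforms of $Z$ at the points blown up in the minimal resolution with normal crossings. For the trefoil it is $2,1,1$.

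\begin{theorem}\label{thm:alg}
Let $K$ be a non-trivial algebraic knot with multiplicity sequence $w_1,\dots,w_r$, and let $L=T_{p,q}$. Assume that
\begin{equation}\label{eq:range2}
\sum_{i=1}^r w_i(w_i+1)<(p+1)(q+1).
\end{equation}
Then the following are equivalent: there is an optimal cobordism from $K$ to $L$; there is an algebraic cobordism from $K$ to $L$; and $H_K\geq H_L$.
\end{theorem}

The necessity of $H_K\geq H_L$ is known. It goes back to Borodzik and Livingston's work on deformations of singularities~\cite{BL}, and for smooth cobordisms it is due to Bodn\'ar, Celoria, and Golla~\cite{BCG}. What is new is its sufficiency. Earlier constructions of cobordisms between torus knots were mostly explicit manipulations of braids and fiber surfaces. They include Baader's scissor equivalences~\cite{Baader}, Feller's classification of optimal cobordisms between torus knots of braid index $2$ and those of braid index $3$ or $4$~\cite{Feller}, and Feller and Park's classification, up to one pair, of genus one cobordisms~\cite{FP}. Feller asked in~\cite{Feller} whether an optimal cobordism between quasi-positive knots can always be replaced by an algebraic one. Theorem~\ref{thm:alg} gives a positive answer for the pairs it covers. On the symplectic side, curves with a prescribed cusp were studied by Etnyre and Golla~\cite{EG}, and McDuff and Siegel related rational cuspidal curves to infinite staircases~\cite{MSi}.

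The proof of Theorem~\ref{thm:alg} has three ingredients. Firstly, we encode the two knots in a homology class $A$ of a rational surface. Inequality~\eqref{eq:range2} allows us to represent $A$ by a pseudoholomorphic divisor, using Taubes's theorem. This step follows McDuff's approach to ellipsoid embeddings~\cite{McD09}. We then show that $H_K\geq H_L$ forces $A$ to pair non-negatively with all pseudoholomorphic curves. This is done in Section~\ref{sec:surface}.

Secondly, the divisor may have multiple components, and it may contain the curves that encode the knots. McDuff and Opshtein analyzed this difficulty in the context of inflation~\cite{MO}. For us it is essential to represent $A$ itself, and not a multiple of it. We use almost complex structures that preserve a ruling, and we move the divisor in a pencil that is only required to be holomorphic along the fibers. The result is a positively braided surface with the correct singularity and the correct link at infinity.

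Thirdly, an approximation argument of Rudolph~\cite{Rudolph} makes this surface algebraic. The last two steps are carried out in Section~\ref{sec:braided}. Section~\ref{sec:semigroups} compares semigroups with ellipsoids, and Section~\ref{sec:questions} lists what remains open.

\section{Semigroups and ellipsoids}\label{sec:semigroups}
For background on plane curve singularities we refer to~\cite{Wall}. Write $0=s_0(K)<s_1(K)<\cdots$ for the elements of $S_K$. The inequality $H_K\geq H_L$ says that $s_k(K)\leq s_k(L)$ for all $k$. The number $s_1(K)$ is the braid index of $K$, so the obstruction from~\cite{FK,Wang} mentioned above is the case $k=1$.

The following bound combines the formula of~\cite[Theorem~1.1]{BCG} for the invariant $\nu^+$ with the inequality $\nu^+\leq g_4$ from~\cite{HW}.

\begin{prop}[\cite{BCG}]\label{prop:BCG}
For algebraic knots $K$ and $L$,
\[d(K,L)\geq g_4(L)-g_4(K)+\max_{k\geq0}\bigl(s_k(K)-s_k(L)\bigr).\]
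In particular, if there is an optimal cobordism from $K$ to $L$, then $H_K\geq H_L$.\qed
\end{prop}

Let $R_{a,b}(n)$ be the number of pairs $(i,j)$ of non-negative integers with $ai+bj<n$.

\begin{theorem}[McDuff~\cite{McD11}]\label{thm:McDuff}
For positive integers $a,b,p,q$, the interior of $E(a,b)$ embeds symplectically into $E(p,q)$ if and only if $R_{a,b}\geq R_{p,q}$.\qed
\end{theorem}

\begin{lemma}\label{lem:RH}
Let $K=T_{a,b}$ and $L=T_{p,q}$. If $R_{a,b}\geq R_{p,q}$, then $H_K\geq H_L$. The converse holds if $ab\leq pq$.
\end{lemma}
\begin{proof}
Each element of $S_K$ is uniquely of the form $ai+bj$ with $0\leq i<b$ and $j\geq0$. Therefore
\[R_{a,b}(n)=\sum_{m\geq0}H_K(n-mab),\]
and likewise for $L$. Since $H_K$ is non-decreasing, this proves the converse statement.

Now assume $R_{a,b}\geq R_{p,q}$. For $n\leq ab$ we have $H_K(n)=R_{a,b}(n)\geq R_{p,q}(n)\geq H_L(n)$. Every integer $n\geq ab$ belongs to $S_K$. So from there on $H_K$ grows by one at each step, and $H_L$ grows by at most one.
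\end{proof}

\begin{example}\label{ex:needed}
The semigroups of $T_{2,7}$ and $T_{3,4}$ are $\{0,2,4,6,7,\dots\}$ and $\{0,3,4,6,7,\dots\}$, so condition (iii) of Theorem~\ref{thm:torus} holds. Both knots have slice genus $3$. An optimal cobordism would be a concordance, which does not exist by~\cite{Litherland}. Thus~\eqref{eq:range} cannot be omitted.
\end{example}

\begin{example}
The semigroups cannot be replaced by $\Upsilon$ in Theorem~\ref{thm:torus}. Take $K=T_{4,9}$ and $L=T_{6,7}$, which satisfy~\eqref{eq:range}. One checks that $0\leq s_k(L)-s_k(K)\leq3$ for $k\neq2$, while $s_2(K)=8$ and $s_2(L)=7$. So there is no optimal cobordism from $K$ to $L$. For algebraic knots and $t\in[0,1]$ one has $\Upsilon(t)+tg_4=\max_k(ts_k-2k)$; see~\cite[Section~2]{FK}. Since $s_2(K)$ is less than the average of $s_1(L)=6$ and $s_3(L)=12$, it follows that $|\Upsilon_L(t)-\Upsilon_K(t)|\leq3t$. As $g_4(L)-g_4(K)=3$, the genus bound from $\Upsilon$ gives no obstruction.
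\end{example}

\section{Pseudoholomorphic curves in a rational surface}\label{sec:surface}
In this section we fix $K$ and $L=T_{p,q}$ as in Theorem~\ref{thm:alg}, and we assume~\eqref{eq:range2} and $H_K\geq H_L$.

\subsection{The surface and the class $A$}
Let $x,y$ be coordinates on $\C^2\subset\P^1\times\P^1$. Let $Y$ be obtained from $\P^1\times\P^1$ by the minimal normal crossings resolution of the curve $\{x^q=y^p\}$ at the point $(\infty,\infty)$. This is a toric surface containing $\C^2$. Put $D_\infty=Y\setminus\C^2$, and let $\Gamma\subset Y$ be the closure of the curve. Its affine part is parametrized by $\tau\mapsto(\tau^p,\tau^q)$.

The curve $\Gamma$ meets $D_\infty$ once and transversally. The intersection point lies on the last exceptional curve $D_*$, along which $x$ and $y$ have poles of orders $p$ and $q$. The function $x^q-y^p$ has a pole along every component of $D_\infty$, and the pole along $D_*$ has order $pq$. Hence
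\begin{equation}\label{eq:Gamma}
\text{$\Gamma$ is homologous to a positive combination of all components of $D_\infty$,}
\end{equation}
and $\Gamma^2=pq$. The canonical class $\kappa$ is minus the sum of $D_\infty$ and the two coordinate axes, so $\kappa\cdot\Gamma=-(p+q+1)$.

Place a germ $Z$ with link $K$ at the origin, not tangent to $\{x=0\}$. Let $X\to Y$ be its minimal normal crossings resolution, with exceptional divisor $D_0$. Let $E_1,\dots,E_r$ be the total transforms of the exceptional curves of the successive blow-ups. We regard $H_2(Y)$ as a subgroup of $H_2(X)$ and also write $\kappa$ for the canonical class of $X$. Set
\[D=D_0\cup D_\infty\qquad\text{and}\qquad A=\Gamma-\sum_{i=1}^r w_iE_i\in H_2(X).\]
The class $A$ meets the components of $D_0$ as the strict transform of $Z$ does, and it meets those of $D_\infty$ as $\Gamma$ does. So for a component $D'$ of $D$,
\begin{equation}\label{eq:AD}
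A\cdot D'=\begin{cases}1&\text{if $D'$ is $D_*$ or the last exceptional curve of $D_0$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

The coordinate $x$ extends to a ruling $x\colon X\to\P^1$. The divisor $D_\infty$ consists of the fiber over $\infty$ and a section $\Lambda$, the strict transform of $\{y=\infty\}$. Note that $A\cdot\Lambda=0$. The fiber over $0$ consists of $D_0$ and the strict transform $\Phi_0$ of $\{x=0\}$, which is a sphere of square $-1$. All other fibers are smooth, and $A$ has degree $p$ on them.

For a homology class $C$, put $e(C)=\frac12(C^2-\kappa\cdot C)$. If $C=B-\sum f_iE_i$ with $B\in H_2(Y)$, then
\begin{equation}\label{eq:e}
e(C)=e(B)-\sum_i\frac{f_i(f_i+1)}2.
\end{equation}
Since $e(\Gamma)=\frac12(p+1)(q+1)$, inequality~\eqref{eq:range2} says that $e(A)>0$.

The assumption on the semigroups enters only through the next lemma.

\begin{lemma}\label{lem:count}
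Let $C=B-\sum f_iE_i$ be a class with $B\in H_2(Y)$ and all $f_i\geq0$. If $e(C)\geq0$ and $0\leq\Gamma\cdot C<pq$, then $A\cdot C\geq0$.
\end{lemma}
\begin{proof}
Put $m=\Gamma\cdot C=\Gamma\cdot B$ and $n=\sum w_if_i$. Then $A\cdot C=m-n$.

Consider the line bundle on $Y$ with class $B$. The curve $\Gamma$ is irreducible with positive square, so it pairs non-negatively with all effective classes. Thus neither $\kappa-B$ nor $B-\Gamma$ is effective. By Riemann--Roch, the bundle has at least $e(B)+1$ independent sections, and no non-zero section vanishes on $\Gamma$. After trivializing the bundle over $\C^2$, the sections become polynomials $G(x,y)$. The polynomials $G(\tau^p,\tau^q)$ form a space of dimension at least $e(B)+1$, so at least $e(B)+1$ different degrees occur among them. These degrees lie in $S_L$. They are at most $m$, because a non-zero section has $m$ zeros on $\Gamma$. Hence
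\[H_L(m+1)\geq e(B)+1.\]

Next let $I$ be the ideal of germs at the origin whose pull-back to $X$ vanishes on the divisor $\sum f_iE_i$. The $i$th blown-up point imposes at most $f_i(f_i+1)/2$ linear conditions. By~\eqref{eq:e}, the colength of $I$ is therefore at most $e(B)$. The strict transform of $Z$ has intersection number $w_i$ with $E_i$. So $I$ is contained in the ideal of germs that meet $Z$ with multiplicity at least $n$, and that ideal has colength $H_K(n)$. Altogether,
\[H_K(n)\leq e(B)<H_L(m+1)\leq H_K(m+1).\]
It follows that $n\leq m$.
\end{proof}

\subsection{Almost complex structures that preserve the ruling}
Fix a K\"ahler form $\omega$ on $X$, and let $J$ be an almost complex structure tamed by $\omega$. By a \emph{$J$-curve} we mean the image of a simple $J$-holomorphic map from a closed connected Riemann surface. A \emph{$J$-divisor} is a finite, possibly empty, sum of $J$-curves with positive integer multiplicities. We use positivity of intersections and the adjunction inequality as in~\cite{MSa}.

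We also need the following standard consequence of the wall-crossing formula~\cite{LL95}, of Taubes's theorem relating Seiberg--Witten invariants to pseudoholomorphic curves~\cite{Taubes,LL99}, and of Gromov compactness. See~\cite[Section~2]{Zhang} for a summary in the setting of tamed structures.

\begin{theorem}[Taubes, Li--Liu]\label{thm:Taubes}
Let $X$ be a smooth rational surface with a K\"ahler form $\omega$, and let $J$ be tamed by $\omega$. If a class $A\in H_2(X)$ satisfies $e(A)\geq0$, then $A$ or $\kappa-A$ is represented by a $J$-divisor.\qed
\end{theorem}

Let $W=\{1<|x|<2\}$, so that the part of $X$ over $W$ is $W\times\P^1$. Let $\nu$ be a smooth vector field on $X$ that is tangent to the fibers, vanishes outside $W\times\P^1$, and vanishes along $\Lambda$. We identify it with its component $\nu(x,y)$ in a fiber coordinate $y$. Let $J_\nu$ be the almost complex structure that is standard outside $W\times\P^1$ and whose $(1,0)$-forms over $W$ are spanned by $dx$ and $dy-\nu\,d\bar x$. A graph $y=y(x)$ is $J_\nu$-holomorphic exactly when
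\begin{equation}\label{eq:dbar}
\frac{\partial y}{\partial\bar x}=\nu(x,y).
\end{equation}
The ruling is $J_\nu$-holomorphic, and $\Lambda$ and all components of fibers are $J_\nu$-curves. For small $\nu$, the structure $J_\nu$ is tamed by $\omega$. We call a $J_\nu$-curve \emph{horizontal} if it is not contained in a fiber. A horizontal curve is a branched cover of the base.

\begin{lemma}\label{lem:generic}
For generic small $\nu$, every horizontal $J_\nu$-curve $C\neq\Lambda$ with $C^2<0$ satisfies $C^2=\kappa\cdot C=-1$.
\end{lemma}
\begin{proof}
We apply the usual transversality argument~\cite[Chapter~3]{MSa}, with the complex structure of the domain allowed to vary. We have to check that the perturbations $\nu$ suffice. Let $u$ parametrize a horizontal curve other than $\Lambda$, and let $\eta$ annihilate the image of the universal linearized operator at $u$. Variations of the domain produce all $(0,1)$-forms of the shape $du\circ\xi$, where $\xi$ takes values in the tangent bundle of the domain. There is an open set of injective points of $u$ that are mapped to $(W\times\P^1)\setminus\Lambda$ and at which $u$ is transverse to the fibers. On this set, variations of $\nu$ produce all compactly supported $(0,1)$-forms with vertical values. The tangent and vertical directions span the tangent space of $X$ there. So $\eta$ vanishes on an open set, and hence everywhere by unique continuation.

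For generic $\nu$, all these curves are therefore regular and have non-negative index. If $g$ is the genus of the domain, this means $g-1-\kappa\cdot C\geq0$. The adjunction inequality gives $C^2\geq 2g-2-\kappa\cdot C\geq g-1$. If $C^2<0$, then $g=0$ and both inequalities are equalities.
\end{proof}

We fix such a $\nu$ and write $J=J_\nu$.

\begin{prop}\label{prop:nef}
The class $A$ is represented by a $J$-divisor $\Theta$, and $A\cdot C\geq0$ for every $J$-curve $C$.
\end{prop}
\begin{proof}
Every $J$-curve $C$ that is not contained in $D$ meets $D_\infty$: a horizontal curve meets the fiber over $\infty$, and $\Phi_0$ and the smooth fibers meet $\Lambda$. By~\eqref{eq:Gamma}, such a curve has $\Gamma\cdot C>0$. The components of $D$ pair non-negatively with $\Gamma$. Since $\Gamma\cdot(\kappa-A)<0$, no $J$-divisor represents $\kappa-A$. As $e(A)>0$, Theorem~\ref{thm:Taubes} provides $\Theta$.

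Assume towards a contradiction that $A\cdot C<0$ for a $J$-curve $C$. Then $C$ is a component of $\Theta$ and $C^2<0$. By~\eqref{eq:AD}, it is not contained in $D$. So $C$ is $\Phi_0$ or a horizontal curve other than $\Lambda$. In both cases $C^2=\kappa\cdot C=-1$, and thus $e(C)=0$. The numbers $f_i=C\cdot E_i$ are non-negative, because each $E_i$ is a sum of components of $D_0$. Moreover, $0<\Gamma\cdot C\leq\Gamma\cdot\Theta=pq$. Lemma~\ref{lem:count} leaves only the possibility $\Gamma\cdot C=pq$.

In that case the $J$-divisor $N=\Theta-C$ satisfies $\Gamma\cdot N=0$, so it is supported in $D$. From $0>A\cdot C=-1+N\cdot C$ we get $N\cdot C=0$. Hence $N^2=A\cdot N\geq0$ by~\eqref{eq:AD}. The intersection form is negative definite on the orthogonal complement of $\Gamma$, so $N$ is null-homologous. But then $e(A)=e(C)=0$, a contradiction.
\end{proof}

\section{Braided curves and proofs of Theorems~\ref{thm:torus} and~\ref{thm:alg}}\label{sec:braided}
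We call a function
\[P(x,y)=y^p+c_1(x)y^{p-1}+\cdots+c_p(x)\]
with smooth coefficients $c_j\colon\C\to\C$ a \emph{braided polynomial} if $P(x,\cdot)$ has simple roots for all but finitely many $x$, and the $c_j$ are holomorphic near these exceptional values. The roots over a large circle in the $x$-plane form a closed $p$-braid, the \emph{braid at infinity} of $P$.

\subsection{Smoothing the divisor}
We keep the assumptions and notation of Section~\ref{sec:surface}.

\begin{prop}\label{prop:braided}
There is a braided polynomial whose zero set has a singular point with link $K$ at the origin, and whose braid at infinity has closure $T_{p,q}$.
\end{prop}
\begin{proof}
Let $C_1,\dots,C_l$ be the horizontal components of $\Theta$. One of them may be $\Lambda$. Choose a finite set $\Sigma\subset\P^1$ that contains $0$, $\infty$, and the images of the other components of $\Theta$, and such that $\Lambda\cup C_1\cup\dots\cup C_l$ consists of disjoint unbranched sheets over $\P^1\setminus\Sigma$. From now on, the word `holomorphic' refers to the original complex structure of $X$.

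\smallskip
\emph{Step 1: we make the curves holomorphic near the fibers over $\Sigma$.}
This is already the case over points outside $\overline W$. Let $\sigma\in\Sigma\cap\overline W$. Consider a point of the fiber over $\sigma$ and a fiber coordinate $v$ near it, which is $y$ or $1/y$. After a substitution $x=\sigma+\tau^M$, the sheets through this point become graphs of distinct smooth functions $v_\alpha(\tau)$. These are permuted when $\tau$ is multiplied by an $M$th root of unity.

By~\eqref{eq:dbar}, a difference $v_\alpha-v_\beta$ satisfies $|\partial_{\bar\tau}(v_\alpha-v_\beta)|\leq\text{const}\cdot|v_\alpha-v_\beta|$. By the similarity principle~\cite[Section~2.3]{MSa}, it vanishes to finite order, and its leading Taylor term is holomorphic:
\begin{equation}\label{eq:lead}
v_\alpha-v_\beta=\lambda_{\alpha\beta}\,\tau^{m_{\alpha\beta}}\bigl(1+O(|\tau|)\bigr),\qquad\lambda_{\alpha\beta}\neq0.
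\end{equation}
Fix an integer larger than all $m_{\alpha\beta}$. Let $\tilde v_\alpha$ be the sum of those terms in the Taylor polynomial of $v_\alpha$ of this degree that do not involve $\bar\tau$. The differences $\tilde v_\alpha-\tilde v_\beta$ also satisfy~\eqref{eq:lead}, with the same leading terms.

Replace $v_\alpha$ by $\rho\tilde v_\alpha+(1-\rho)v_\alpha$, where $\rho$ is a cut-off function of $|\tau|$ with small support that equals $1$ near $0$. By~\eqref{eq:lead}, the new sheets are still disjoint for $\tau\neq0$. The replacement commutes with the roots of unity, so it descends to $X$. It leaves $\Lambda$ and all homology classes unchanged. We keep the names $C_i$ and $\Theta$ for the modified objects.

\smallskip
\emph{Step 2: we construct a line bundle with two sections.}
Near the fibers over $\Sigma$, the divisor $\Theta$ has holomorphic local equations. Elsewhere, a sheet $v=v(x)$ of multiplicity $n$ has the local equation $(v-v(x))^n$. These equations define a smooth complex line bundle $\L$ on $X$ and a section $f$ with zero divisor $\Theta$. Both are holomorphic on each fiber, and holomorphic near the fibers over $\Sigma$. The first Chern class of $\L$ is dual to $A$.

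For each $i$, we have $A\cdot C_i\geq0$ by Proposition~\ref{prop:nef}. Mark $A\cdot C_i$ points on $C_i$. We choose all marked points in different fibers, over points outside $\Sigma\cup\overline W$, and we add these base points to $\Sigma$.

Let $\sigma\in\Sigma$. For each component $\Phi$ of the fiber over $\sigma$, we have $A\cdot\Phi\geq0$, again by Proposition~\ref{prop:nef}. Choose $A\cdot\Phi$ small holomorphic disks transverse to $\Phi$, at distinct points that lie on no other component of the fiber and on no $C_i$. There is one exception: if the fiber contains a marked point of $C_i$, then one of the $p$ disks is to pass through that point, transversally to $C_i$.

Over a small disk about $\sigma$, the surface $X$ is a blow-up of the product of this disk with $\P^1$. A holomorphic line bundle there is determined by its degrees on the components of the central fiber. So the union of the chosen disks is the zero divisor of a holomorphic section $h$ of $\L$ near this fiber.

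Choose disjoint closed disks $B_\sigma$ about the points of $\Sigma$, small enough that the above holds on a neighborhood of each, and that the marked points are the only zeros of $h$ on the $C_i$ over these disks. The pull-back of $\L$ to the closed surface parametrizing $C_i$ has degree $A\cdot C_i$. Over the disks $B_\sigma$, the section $h$ has exactly $A\cdot C_i$ zeros on this surface, all simple and positive. The preimage of the $B_\sigma$ in the surface is a union of disjoint disks, so its complement is connected. Therefore $h$ extends smoothly over the rest of $C_i$ without further zeros.

Over a point outside the $B_\sigma$, the curves $C_i$ meet the fiber in at most $p$ points, and $\L$ has degree $p$ on the fiber. So holomorphic sections on the fiber can take arbitrary values at these points. Using a partition of unity on the base, we extend $h$ to a smooth section of $\L$ on $X$ that is holomorphic on each fiber and has the chosen values on the $C_i$ and over the $B_\sigma$.

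\smallskip
\emph{Step 3: we move $\Theta$ in the pencil.}
Let $F$ be the zero set of $f-\varepsilon h$ for small $\varepsilon\neq0$. Over the disks $B_\sigma$ it is a holomorphic divisor.

Consider the compact set obtained by removing the interiors of the $B_\sigma$ from the base. Over it, $F$ lies close to the $C_i$. Near a sheet of multiplicity $n$, it is given by
\[(v-v(x))^n=\varepsilon\,u(x,v),\]
where $u$ is nowhere zero and holomorphic in $v$. For small $\varepsilon$ this equation has $n$ simple roots close to $v(x)$, all different from $v(x)$. So over this set $F$ consists of $p$ disjoint sheets. They avoid $\Lambda$, whether or not $\Lambda$ is one of the $C_i$.

Next, $F$ contains no component $D'$ of $D$. Indeed, if $D'$ belongs to $\Theta$, then $f$ vanishes on $D'$ and $h$ does not vanish identically on it. Otherwise $f$ does not vanish identically on $D'$, and $\varepsilon$ is small. All intersections of $F$ with $D$ lie over the disks $B_\sigma$, so they count positively. By~\eqref{eq:AD}, $F$ meets $D$ in exactly two points, transversally. One lies on $D_*$, the other on the last exceptional curve of $D_0$, and neither lies on a second component of $D$.

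In particular, $F$ is disjoint from $\Lambda$, so it contains neither $\Phi_0$ nor a smooth fiber. Its image in $\C^2$ is therefore the zero set of a monic polynomial $P$ of degree $p$ in $y$. The coefficients of $P$ are smooth in $x$, holomorphic on the $B_\sigma\cap\C$, and meromorphic at $\infty$. Multiple roots occur only over the interiors of the $B_\sigma$. There are finitely many such values of $x$, because the discriminant is non-zero on the boundary circles. So $P$ is a braided polynomial.

Near $D_0$, the curve $F$ is a single disk that meets $D_0$ in the same way as the strict transform of $Z$. Its image is a germ with the same multiplicity sequence as $Z$, so its link is $K$. Near the fiber over $\infty$, the curve $F$ is a single disk transverse to $D_*$. It has a parametrization
\[x=\tau^{-p},\qquad y=\lambda\tau^{-q}\bigl(1+O(\tau)\bigr),\qquad\lambda\neq0.\]
Since $p$ and $q$ are coprime, the braid at infinity is the standard $p$-strand braid with closure $T_{p,q}$.
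\end{proof}

\subsection{From braided polynomials to algebraic curves}
The next lemma adapts Rudolph's construction of algebraic curves bounded by quasi-positive braids~\cite{Rudolph}, keeping track of one singular point.

\begin{lemma}\label{lem:Rudolph}
Let $P$ be a braided polynomial whose zero set has a singular point with link a knot $K$ at the origin, and whose braid at infinity closes to a knot $L$. Then there is an algebraic cobordism from $K$ to $L$.
\end{lemma}
\begin{proof}
The values of $x$ for which $P$ has a multiple root include $0$. Surround them by small disjoint closed disks on which the coefficients $c_j$ are holomorphic. Join the disks by arcs to form a contractible compact set $T\subset\C$.

By Mergelyan's theorem, the $c_j$ can be approximated uniformly on $T$ by polynomials. The derivatives at $0$ then converge as well. After a small correction, we may therefore assume that the approximations agree with the $c_j$ to any given order at $0$. This yields a polynomial $Q(x,y)$, monic of degree $p$ in $y$. By finite determinacy of isolated singularities, we may assume that its zero set has link $K$ at the origin.

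For a close enough approximation, all convex combinations of $P$ and $Q$ have simple roots over the topological boundary of $T$. The same then holds over the boundary of a thin closed disk neighborhood $U$ of $T$. So $P$ and $Q$ define the same closed braid over $\partial U$. This is the braid at infinity of $P$, since $P$ has simple roots outside $U$.

Take a conformal map from the unit disk onto $U$ that fixes $0$. Approximate it uniformly by a polynomial $\psi$ with $\psi(0)=0$ and $\psi'(0)\neq0$. For $\delta>0$, the algebraic curve $Q(\psi(x),y/\delta)=0$ has a singular point with link $K$ at the origin. Near the circle $|x|=1$, it consists of $p$ disjoint sheets that form a braid with closure $L$. As $\delta\to0$, these sheets converge in $C^1$ to the $x$-axis. So for small $\delta$ the curve meets the unit sphere transversally in $L$. It also meets a sufficiently small sphere about the origin transversally in $K$. For a generic small $\delta'$, the curve $Q(\psi(x),y/\delta)=\delta'$ is smooth and meets the two spheres in the same knots.
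\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Algebraic cobordisms are optimal by~\cite{KM}. An optimal cobordism from $K$ to $L$ implies $H_K\geq H_L$ by Proposition~\ref{prop:BCG}. If $H_K\geq H_L$, then Proposition~\ref{prop:braided} and Lemma~\ref{lem:Rudolph} provide an algebraic cobordism from $K$ to $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
The multiplicity sequence of $T_{a,b}$ is given by the Euclidean algorithm. It satisfies $\sum w_i^2=ab$ and $\sum w_i=a+b-1$. So $\sum w_i(w_i+1)=(a+1)(b+1)-2$, and~\eqref{eq:range} implies~\eqref{eq:range2}. By Theorem~\ref{thm:alg}, conditions (i), (ii), and (iii) are equivalent.

By Theorem~\ref{thm:McDuff} and Lemma~\ref{lem:RH}, (iv) implies (iii). Conversely, (iii) for large $n$ gives $(a-1)(b-1)\leq(p-1)(q-1)$. Adding this to~\eqref{eq:range} yields $ab\leq pq$. Now Lemma~\ref{lem:RH} and Theorem~\ref{thm:McDuff} give (iv).
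\end{proof}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:staircase}]
Put $s=b/a>1$ and $\mu=a\,c(s)$. Comparing volumes gives $\mu\geq\sqrt{ab}=a\sqrt s$.

Let $n$ be the smallest integer with $n>\mu+\sqrt s-1$. Then $n>\mu$, so $E(a,b)$ embeds into $E(n,n)\subset E(n,n+1)$. Moreover,
\[(n+1)^2>(a+1)^2s=(a+1)(b+s)>(a+1)(b+1).\]
So Theorem~\ref{thm:torus} applies, and $n(a,b)\leq n\leq\mu+\sqrt s$.

For the other inequality, let $n=n(a,b)$. Comparing genera gives
\[(a-1)^2s=(a-1)(b-s)\leq(a-1)(b-1)\leq n^2.\]
Hence $\sqrt{ab}\leq n+\sqrt s$, and $m=n+\lceil\sqrt s\,\rceil$ satisfies $ab\leq m(m+1)$. There is an optimal cobordism from $T_{n,n+1}$ to $T_{m,m+1}$, given by deleting generators from the standard braid of the latter. So there is one from $T_{a,b}$ to $T_{m,m+1}$. By Proposition~\ref{prop:BCG}, Lemma~\ref{lem:RH}, and Theorem~\ref{thm:McDuff}, the interior of $E(a,b)$ embeds into $E(m,m+1)\subset E(m+1,m+1)$. Thus $\mu\leq m+1\leq n+\sqrt s+2$.
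\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
We first check that $ab\leq pq$. If $a+b\geq p+q$, this follows from~\eqref{eq:range}. Otherwise $ab\leq a(p+q-a)\leq pq$, because $(p-a)(q-a)\geq0$.

By Theorems~\ref{thm:torus} and~\ref{thm:McDuff}, it suffices to show that $R_{a,b}(u+1)\geq R_{p,q}(u+1)$ for all integers $u\geq0$. For $u<q$, the right-hand side is $\lfloor u/p\rfloor+1$, and the left-hand side is at least $\lfloor u/a\rfloor+1$.

For $u\geq q$, we count lattice points row by row. If $\theta$ is the fractional part of $u/b$, then
\[\sum_{j\geq0}\max(u-bj,0)=\frac{u^2}{2b}+\frac u2+\frac b2\,\theta(1-\theta),\]
and likewise with $q$ in place of $b$. This gives
\[R_{p,q}(u+1)\leq\frac{u^2}{2pq}+\frac u{2p}+\frac q{8p}+\frac uq+1\leq\frac{u^2}{2pq}+\frac{3u}p\leq\frac{u^2}{2ab}+\frac u{2a}\leq R_{a,b}(u+1).\qedhere\]
\end{proof}

\section{Questions}\label{sec:questions}
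Our construction starts from Theorem~\ref{thm:Taubes}, so it says nothing about the pairs in~\eqref{eq:strip}. Example~\ref{ex:needed} shows that semigroups do not decide the problem there. However, the corresponding ellipsoids in that example violate the volume constraint.

\begin{question}
If the interior of $E(a,b)$ embeds symplectically into $E(p,q)$, is there always an optimal cobordism from $T_{a,b}$ to $T_{p,q}$?
\end{question}

When the conditions of Theorem~\ref{thm:torus} hold, the theorem determines the cobordism distance. When they fail, we only know the lower bound of Proposition~\ref{prop:BCG}.

\begin{question}
For torus knots $K$ and $L$ with $g_4(K)\leq g_4(L)$, is the inequality in Proposition~\ref{prop:BCG} an equality for almost all pairs?
\end{question}

The larger knot enters our proof as the link at infinity of a plane curve. This is why we need it to be a torus knot, while the smaller knot may be any algebraic knot.

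\begin{question}
Does Theorem~\ref{thm:alg} have an analog in which $L$ is an arbitrary algebraic knot?
\end{question}

\end{document}
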